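\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\numberwithin{thm}{section}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\0}{\mathbf{0}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title{Hadwiger's Inequality for Arbitrary Lattices via Okounkov Bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove Hadwiger's inequality between the volume and the surface area of a lattice-free convex body for every lattice and in every dimension, with the optimal constant. This settles the lattice-free case of a conjecture of Wills. The proof replaces Steiner symmetrization by the Okounkov body at the identity of an algebraic torus, and it applies to anisotropic surface areas as well. We also show that equality never holds in dimension at least two.
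\end{abstract}
\maketitle

\section{Introduction}
Let $K\subset \R^n$ be a convex body, that is, a compact convex set with non-empty interior, of volume $V(K)$ and surface area $S(K)$. A classical theorem of Hadwiger \cite{Had70} says that
$$V(K)\leq \tfrac12 S(K), \quad\text{if the interior of $K$ contains no point of } \Z^n.$$
Two choices are built into this statement: the lattice $\Z^n$, and the Euclidean unit ball $B$ that is used to measure the boundary. The classical proof, by Steiner symmetrization along the coordinate axes, needs the two to be compatible, because the axes have to be orthogonal and have to be spanned by a lattice basis. A general lattice has no such axes.

Let $\Lambda\subset\R^n$ be any lattice of full rank, let $\Lambda^*=\{v \mid \langle v,\Lambda\rangle\subset\Z\}$ be its dual, and let $\lambda$ be the length of a shortest non-zero vector of $\Lambda^*$. Then $D_{n-1}(\Lambda)=\lambda\det\Lambda$ is the least determinant of a sublattice of rank $n-1$. Wills conjectured that Hadwiger's theorem carries over to $\Lambda$ once $V$ is replaced by $V/\det\Lambda$ and $S$ by $S/D_{n-1}(\Lambda)$; see \cite{SW91} and \cite{Sch92}. (The conjecture was formulated for the lower bound of \cite{BHW72} on the number of lattice points of $K$. We only treat the lattice-free case, and make no claim about that counting inequality.) Schnell and Wills \cite{SW91} settled the planar case, and Schnell \cite{Sch92} obtained an inequality in all dimensions with a constant that grows with $n$. The difficulty of passing to other lattices is pointed out again in \cite[\S1]{CSS22}. A smaller loss comes from the recent work on the subspace flatness conjecture, \cite{RR23} and \cite{Flat26}, combined with the isoperimetric inequality and Minkowski's theorem. However, subspace flatness itself cannot hold with a factor smaller than the order of $\log n$, \cite{KL88}, so that deduction does not give a constant independent of the dimension.

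Recall that the covering radius of $K$ is
$$\mu(K)=\min\{t>0 \mid tK+\Lambda=\R^n\}.$$
We call $K$ \emph{lattice-free} if its interior does not meet $\Lambda$. In that case, $\mu(K)\geq 1$. Our main result is the following.

\begin{thm}\label{T: main 1}
For every lattice $\Lambda\subset\R^n$ and every convex body $K\subset\R^n$, we have
$$\mu(K)\leq \frac{S(K)}{2\lambda\, V(K)}.$$
In particular, if $K$ is lattice-free, then
$$\frac{V(K)}{\det\Lambda}\leq \frac12\cdot\frac{S(K)}{D_{n-1}(\Lambda)}.$$
\end{thm}

Three special cases show the range of the theorem. For $\Lambda=\Z^n$, we have $\lambda=1$, and we get Hadwiger's inequality back. For $K=B$ and an arbitrary lattice, it reads $\mu(B)\lambda\leq n/2$, which is Banaszczyk's transference theorem \cite{Ban93}. Finally, if $K$ is a large piece of the slab between two consecutive lattice hyperplanes at distance $1/\lambda$, the two sides are almost equal. The first case was proved by symmetrization and the second by harmonic analysis, and our proof has one step of each kind.

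The symmetrization step works with an arbitrary convex body $C$ in the place of $B$. Let $d_k(C)$ be the least degree of a non-zero real polynomial that vanishes on $kC\cap\Lambda$, and set
$$\eps(C)=\limsup_{k\to\infty}\frac{d_k(C)}{k}.$$
When $C$ is a lattice polytope, $\eps(C)$ is the Seshadri constant of the associated polarized toric variety at the identity of the torus, by \cite[Theorem 5.1.17]{Laz04}. This constant was brought into the geometry of numbers by Ambro and Ito \cite{AI20}.

\begin{thm}\label{T: main 2}
For any two convex bodies $K, C\subset\R^n$ and any $t\geq 0$, we have
$$V(K+tC)\geq \big(1+t\,\mu(K)\,\eps(C)\big)\,V(K).$$
\end{thm}

Taking $C=K$ and letting $t\to0$ gives $\mu(K)\eps(K)\leq n$, which corresponds to the usual consequence of Kawamata-Viehweg Vanishing for adjoint line bundles with a large Seshadri constant. What is gained in Theorem \ref{T: main 2} is that the local positivity is measured on $C$, and not on $K$.

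It remains to know $\eps(B)$. The lattice width of $C$ is
$$w(C)=\min_{v\in\Lambda^*\setminus\{0\}}\ \max_{x,x'\in C}\langle v,x-x'\rangle,$$
so $w(B)=2\lambda$. In general, $\eps(C)$ and $w(C)$ agree up to a factor depending on $n$, \cite{AI20}. The harmonic analysis step shows that for ellipsoids no factor is lost.

\begin{thm}\label{T: main 3}
For every ellipsoid $E\subset\R^n$ and every lattice, $\eps(E)=w(E)$.
\end{thm}

The three theorems are proved in \S2. In \S3, we show that the constant of Theorem \ref{T: main 1} is optimal for each lattice and is not attained when $n\geq2$, and that Theorem \ref{T: main 2} becomes false with $w(C)$ in the place of $\eps(C)$.

\section{The proof of the Hadwiger-type inequalities}
Theorem \ref{T: main 2} is unchanged if we apply one linear isomorphism to $K$, $C$ and $\Lambda$. So, until the end of its proof, we assume $\Lambda=\Z^n$. For $\alpha,\beta\in\R^n$, we write $\alpha\leq\beta$ if this holds in each coordinate, and $[\0,\alpha]=\{\beta\mid \0\leq\beta\leq\alpha\}$. We put $\1=(1,\dots,1)$, write $|\alpha|=\sum\alpha_i$ for a multi-index $\alpha\in\N^n$, and let $\Sigma$ be the simplex with vertices $\0,e_1,\dots,e_n$.

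Expand each Laurent polynomial $f\in\Q[x_1^{\pm1},\dots,x_n^{\pm1}]$ at the identity of the torus, in the coordinates $y_i=x_i-1$. For a monomial, this is
\begin{equation}\label{E: expansion}
x^m=\sum_{\alpha\in\N^n}\binom{m}{\alpha}y^\alpha\in\Z[[y]],\qquad \binom m\alpha=\prod_i\binom{m_i}{\alpha_i}.
\end{equation}
Order $\N^n$ first by $|\alpha|$ and then lexicographically. For $f\neq0$, let $\nu(f)$ be the smallest exponent that occurs in the expansion of $f$. The order is compatible with addition, so $\nu(fg)=\nu(f)+\nu(g)$. Note that $\nu(x^m)=\0$.

\begin{definition}
For a convex body $K$ and an integer $k\geq1$, let $R_k(K)$ be the $\Q$-span of the monomials $x^m$ with $m\in kK\cap\Z^n$, and let $\Gamma_k(K)=\nu(R_k(K)\setminus\{0\})$. The \emph{Okounkov body} of $K$ is
$$\Delta(K)=\overline{\bigcup_{k\geq1}\tfrac1k\Gamma_k(K)}\subset\R^n_{\geq0}.$$
\end{definition}

This is an instance of the construction of \cite{Oko96}, \cite{LM09} and \cite{KK12}. Parts (1) and (2) of the next proposition are standard features of it. Part (3) comes from the differentiation of sections at a general point, compare \cite{FL25}, and part (4) is a version of the relation with jet separation in \cite{KL17}. We include proofs, since they are short in our setting.

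\begin{prop}\label{P: body}
Let $K$ and $K'$ be convex bodies.
\begin{enumerate}
\item $\Delta(K)$ is a convex body, and $V(\Delta(K))=V(K)$.
\item $\Delta(K)+\Delta(K')\subset\Delta(K+K')$, and $\Delta(tK)=t\Delta(K)$ for rational $t>0$.
\item If $\alpha\in\Gamma_k(K)$, then $[\0,\alpha]\cap\Z^n\subset\Gamma_k(K)$. If $\gamma\in\Delta(K)$, then $[\0,\gamma]\subset\Delta(K)$.
\item $\eps(K)\Sigma\subset\Delta(K)$.
\end{enumerate}
\end{prop}

\begin{proof}
We write $R_k$, $\Gamma_k$ and $\Delta$ for the objects attached to $K$. Multiplying Laurent polynomials gives
$$\Gamma_k+\Gamma_l\subset\Gamma_{k+l}\quad\text{and}\quad \Gamma_k(K)+\Gamma_k(K')\subset\Gamma_k(K+K').$$
In particular, $\frac1k\Gamma_k\subset\frac1{jk}\Gamma_{jk}$, so the union that defines $\Delta$ can be taken over the multiples of any fixed integer. This union is closed under midpoints, hence $\Delta$ is convex. We also get (2), using $\Gamma_{bk}(\frac abK)=\Gamma_{ak}(K)$. If $K\subset[-c,c]^n$ with $c\in\N$, and $f\in R_k$ is non-zero, then $x^{ck\1}f$ is a polynomial of degree at most $2ck$ in each $y_i$, with the same value of $\nu$ as $f$. Hence $\Delta$ is bounded.

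For (3), the operator $x_i\,\partial/\partial x_i=(1+y_i)\,\partial/\partial y_i$ preserves $R_k$. If $\nu(f)=\alpha$ and $\alpha_i>0$, then $\nu(x_i\,\partial f/\partial x_i)=\alpha-e_i$, because we are in characteristic zero. This proves the first statement. Applying it to $j\alpha\in\Gamma_{jk}$ for all $j$, we see that $[\0,\alpha/k]\subset\Delta$, and the second statement follows by taking limits.

Next, we compute the volume. By Gaussian elimination,
$$\#\Gamma_k=\dim R_k=\#(kK\cap\Z^n)=V(K)k^n+o(k^n).$$
Since $\Gamma_k\subset k\Delta\cap\Z^n$, we get $V(K)\leq V(\Delta)$. For the converse, choose $r_0\geq1$ such that $rK$ contains a lattice point for all $r\geq r_0$. Then $\0\in\Gamma_r$ for these $r$. Fix $0<\theta<1$ and $\alpha\in\Gamma_l$. Writing a large $k$ as $jl+r$ with $r_0\leq r<r_0+l$, we have $j\alpha\in\Gamma_k$. By (3), $\Gamma_k$ contains every integer point of $\theta k[\0,\alpha/l]$ once $k$ is large. Hence $V(K)\geq\theta^nV(U)$ for any finite union $U$ of boxes $[\0,\alpha/l]$ with $l\geq 1$ and $\alpha\in\Gamma_l$. These countably many boxes cover the interior of $\Delta$, so $V(K)\geq V(\Delta)$. This proves (1).

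For (4), let $k\geq r_0$ and $d=d_k(K)\geq1$. By the definition of $d$, the polynomials $m\mapsto\binom m\alpha$ with $|\alpha|<d$ are linearly independent as functions on $kK\cap\Z^n$. By (\ref{E: expansion}), this says that $R_k\to\Q[[y]]/(y_1,\dots,y_n)^d$ is surjective. Our order compares total degrees first, so $\Gamma_k$ contains every $\alpha$ with $|\alpha|<d$. Therefore $\frac{d-1}{k}\Sigma\subset\Delta$, and we let $k\to\infty$.
\end{proof}

The body $\Delta(K)$ plays the role that the Steiner symmetral has in the classical proof. For this, it has to retain some information about covering. The next proposition provides it. Its proof is a reduction modulo $p$, modelled on Fedder's criterion for $F$-purity \cite{Fed83}.

\begin{prop}\label{P: covering}
If $\1$ lies in the interior of $\Delta(K)$, then $\mu(K)<1$.
\end{prop}

\begin{proof}
By Proposition \ref{P: body}(2), the hypothesis still holds for $tK$ with some rational $t<1$. So it is enough to show that the hypothesis implies $K+\Z^n=\R^n$.

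There are $k\geq 1$ and $\alpha\in\Gamma_k(K)$ with $\alpha\geq k\1$. By Proposition \ref{P: body}(3), we can find $f\in R_k(K)$ with $\nu(f)=k\1$, and we may take it to have integer coefficients. Let $c\in\Z\setminus\{0\}$ be the coefficient of $y^{k\1}$ in $f$. Fix a prime $p$ that does not divide $ck$. There are arbitrarily large powers $q$ of $p$ with $q\equiv1 \pmod k$. For such $q$, set
$$g=f^{(q-1)/k}\in R_{q-1}(K).$$
Then $\nu(g)=(q-1)\1$, and the corresponding coefficient $c'=c^{(q-1)/k}$ is prime to $p$. Any other monomial $y^\beta$ in the expansion of $g$ has $|\beta|\geq n(q-1)$, hence $\beta_i\geq q$ for some $i$. Since $x_i^q-1=y_i^q$ in characteristic $p$, we have
$$\F_p[\Z^n/q\Z^n]=\F_p[x^{\pm1}]/(x_1^q-1,\dots,x_n^q-1)=\F_p[[y]]/(y_1^q,\dots,y_n^q),$$
and the image of $g$ in this ring is
$$c'\prod_i y_i^{q-1}=c'\prod_i(1+x_i+\dots+x_i^{q-1}).$$
Every element of $\Z^n/q\Z^n$ appears here with a non-zero coefficient. So every residue class modulo $q$ contains an exponent of the Laurent polynomial $g$, which is a point of $(q-1)K$. In other words,
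$$\tfrac1q\Z^n\subset\tfrac{q-1}{q}K+\Z^n.$$
Letting $q\to\infty$, we see that the closed set $K+\Z^n$ is dense in $\R^n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T: main 2}]
Rescaling $K$ and $t$ by the same factor, we may assume $\mu(K)=1$. By continuity, we may assume that $t$ is rational and positive. Write $\Delta=\Delta(K)$ and $\eps=\eps(C)$.

By Proposition \ref{P: covering}, $\1$ is not an interior point of $\Delta$. So there is $b\neq0$ with $\langle b,\gamma\rangle\leq\langle b,\1\rangle$ for all $\gamma\in\Delta$. Set $a_i=\max(b_i,0)$. Taking $\gamma=\0$ shows that $a\neq0$. By Proposition \ref{P: body}(3), a point of $\Delta$ stays in $\Delta$ if we replace by zero its coordinates with $b_i<0$. Hence $\langle a,\gamma\rangle\leq\langle b,\1\rangle\leq\langle a,\1\rangle$ on $\Delta$. After rescaling $a$, we have
\begin{equation}\label{E: separation}
a\geq\0,\qquad \sum_i a_i=1,\qquad \langle a,\gamma\rangle\leq1\ \text{ for all }\gamma\in\Delta.
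\end{equation}
Let $A$ be the diagonal matrix with entries $a_i$. Then (\ref{E: separation}) gives $A\Delta\subset\Sigma$. By Proposition \ref{P: body}(4) and (2),
\begin{equation}\label{E: inclusions}
(I+t\eps A)\Delta\subset\Delta+t\eps\Sigma\subset\Delta+\Delta(tC)\subset\Delta(K+tC).
\end{equation}
Taking volumes and using Proposition \ref{P: body}(1), we conclude that
$$V(K+tC)\geq\prod_i(1+t\eps a_i)\,V(K)\geq(1+t\eps)V(K).$$
\end{proof}

We now return to a general lattice in Euclidean space. Theorem \ref{T: main 3} rests on the following zero estimate. Its proof applies Poisson summation to the square of a band-limited function, a device that goes back to Siegel's proof of Minkowski's theorem \cite{Sie35}.

\begin{prop}\label{P: zero estimate}
Assume $\lambda=1$, and fix $0<\delta<1$. The following holds for all sufficiently large integers $r$ and all $c\in\R^n$. If a real polynomial $P$ of degree at most $(2-\delta)r$ vanishes on $(c+\Lambda)\cap(1+\delta)rB$, then $P=0$.
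\end{prop}

\begin{proof}
Set $s=\lfloor\delta r\rfloor$ and $R=(1+\delta)r$. We take $r$ so large that $s\geq n+1$. In particular, $R\geq r+1$. Suppose $P\neq0$, and define
$$\omega(t)=\prod_{j=-r}^{r}(t-j),\qquad g(t)=\frac{\sin\pi t}{\omega(t)},\qquad F(x)=P(x)\,g(\|x\|).$$
The function $g$ is even and entire. The real function $F$ on $\R^n$ is non-zero and tends to zero at infinity, so we may rescale $P$ to get $\max_{\R^n}|F|=1$.

We first show that $F$ is very small outside $RB$. Let $u$ be a unit vector. The polynomial $t^sP(tu)$ has degree at most $2r$, so we have the partial fraction decomposition
$$\frac{t^sP(tu)}{\omega(t)}=\sum_{j=-r}^r\frac{j^sP(ju)}{\omega'(j)(t-j)}.$$
Since $g(j)=(-1)^j\pi/\omega'(j)$ for $|j|\leq r$, multiplying by $\sin\pi t$ gives
$$t^sF(tu)=\frac{\sin\pi t}{\pi}\sum_{j=-r}^r\frac{(-1)^jj^sF(ju)}{t-j}.$$
For $t\geq r+1$, the right hand side is at most $(2r+1)r^s/\pi\leq r^{s+1}$ in absolute value. Hence
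\begin{equation}\label{E: decay}
|F(x)|\leq r\,(r/\|x\|)^s,\quad\text{for }\|x\|\geq r+1.
\end{equation}
In particular, $F\in L^1\cap L^2$.

Next, we locate the support of $\widehat F(\xi)=\int F(x)e^{-2\pi i\langle x,\xi\rangle}dx$. As $g$ is even, $F$ extends to the entire function $P(z)g(\sqrt{\zeta})$ on $\C^n$, where $\zeta=\sum z_i^2$. We have $|g(t)|\leq C_0e^{\pi|\im t|}$ on $\C$ for some constant $C_0$, and
$$(\im\sqrt\zeta)^2=\tfrac12(|\zeta|-\re\zeta)\leq\|\im z\|^2.$$
So $|F(z)|\leq C_1(1+\|z\|)^{2r}e^{\pi\|\im z\|}$ for some $C_1$. By the Paley-Wiener-Schwartz theorem \cite[Theorem 7.3.1]{Hor90}, an entire function with this bound has its Fourier transform supported in $\frac12B$. Therefore $\widehat{F^2}=\widehat F*\widehat F$ vanishes wherever $\|\xi\|\geq1$. Because $\lambda=1$, it vanishes on $\Lambda^*\setminus\{0\}$.

By (\ref{E: decay}), the $\Lambda$-periodic function $x\mapsto\sum_{m\in\Lambda}F(x+m)^2$ is continuous. Its Fourier coefficients are $\widehat{F^2}(v)/\det\Lambda$, for $v\in\Lambda^*$, so it is constant. Evaluating it at a point where $|F|=1$ shows that the constant is at least $1$. Evaluating it at $c$, and using the vanishing of $P$ together with (\ref{E: decay}), we get
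\begin{align*}
1\leq\sum_{\substack{x\in c+\Lambda\\ \|x\|>R}}F(x)^2
&\leq r^2(1+\delta)^{-2s}\sum_{\substack{x\in c+\Lambda\\ \|x\|>R}}\Big(\frac R{\|x\|}\Big)^{n+1}\\
&\leq C_\Lambda\, r^2R^n(1+\delta)^{-2s},
\end{align*}
where $C_\Lambda$ depends only on $\Lambda$. The last expression tends to zero as $r\to\infty$, which is a contradiction for large $r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T: main 3}]
The set $kE\cap\Lambda$ lies on at most $kw(E)+1$ parallel hyperplanes, so $\eps(E)\leq w(E)$. For the other inequality, apply a linear isomorphism to $E$ and $\Lambda$, so that $E$ is a Euclidean ball of some radius $\rho$, and $\lambda=1$. Then $w(E)=2\rho$. Fix $0<\delta<1$ and let $r=\lfloor k\rho/(1+\delta)\rfloor$. After moving the center of $kE$ to the origin, Proposition \ref{P: zero estimate} gives $d_k(E)>(2-\delta)r$ for large $k$. Hence $\eps(E)\geq\rho(2-\delta)/(1+\delta)$, and we let $\delta\to0$.
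\end{proof}

\begin{proof}[Proof of Theorem \ref{T: main 1}]
By Theorem \ref{T: main 3}, $\eps(B)=2\lambda$. So Theorem \ref{T: main 2} gives
$$S(K)=\lim_{t\to0^+}\frac{V(K+tB)-V(K)}{t}\geq2\lambda\,\mu(K)\,V(K).$$
The second statement follows from $\mu(K)\geq1$ and $D_{n-1}(\Lambda)=\lambda\det\Lambda$.
\end{proof}

\begin{remark}
The body $\Delta(K)$ depends on the basis of $\Lambda$ that we used to identify it with $\Z^n$. The inclusion $2\lambda\Sigma\subset\Delta(B)$ holds for every basis, however far from orthogonal, since it only involves total degrees. This is why the proof needs no reduced basis and loses no factor depending on $n$.
\end{remark}

\section{Sharpness, and a counter-example for the lattice width}
We first check that the constant in Theorem \ref{T: main 1} cannot be improved for any lattice. For $n=1$, the inequality is an equality, so assume $n\geq2$. Choose $v\in\Lambda^*$ with $\|v\|=\lambda$, and let
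$$K_R=(RB\cap v^\perp)+\{tv/\lambda^2\mid 0\leq t\leq1\}.$$
This cylinder lies in the slab $0\leq\langle v,x\rangle\leq1$, so it is lattice-free. Its height is $1/\lambda$, and
$$\frac{S(K_R)}{V(K_R)}=2\lambda+\frac{n-1}{R}\longrightarrow2\lambda,\quad\text{as }R\to\infty.$$

On the other hand, the bound is not attained.

\begin{prop}
If $n\geq2$, then $\mu(K)<S(K)/(2\lambda V(K))$ for every convex body $K$.
\end{prop}

\begin{proof}
Suppose not. After rescaling, $\mu(K)=1$ and $S(K)=2\lambda V(K)$. Form $\Delta=\Delta(K)$ with respect to a basis of $\Lambda$, so that $V(\Delta)=V(K)/\det\Lambda$, and take $a$ and $A$ as in (\ref{E: separation}). Let $u=u(\gamma)$ be the outer unit normal of $\Delta$, which is unique at almost every $\gamma\in\partial\Delta$. Let $h(u)=\max(0,u_1,\dots,u_n)$ be the support function of $\Sigma$. By (\ref{E: inclusions}), we have $V(\Delta+2\lambda t\Sigma)\leq V(K+tB)/\det\Lambda$, with equality at $t=0$. Differentiating at $t=0$, and then using the divergence theorem, we get
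$$\int_{\partial\Delta}h(u)\leq V(\Delta)=\int_{\partial\Delta}\langle A\gamma,u\rangle.$$
Since $A\gamma\in\Sigma$, we have $\langle A\gamma,u\rangle\leq h(u)$, so the two are equal almost everywhere.

Consider a point $\gamma\in\partial\Delta\cap\R^n_{>0}$ at which the normal is unique and this equality holds. By Proposition \ref{P: body}(3), $u\geq\0$. Then $\sum a_i\gamma_iu_i=\max_iu_i$ forces $\langle a,\gamma\rangle=1$, and $u_i=\max_ju_j$ whenever $a_i>0$. The first condition implies that $u$ is proportional to $a$, so the non-zero $a_i$ are all equal. Such points are dense in $\partial\Delta\cap\R^n_{>0}$, and every ray in $\R^n_{>0}$ issuing from the origin meets this set. It follows that
$$\Delta=\{\gamma\geq\0\mid\langle a,\gamma\rangle\leq1\}.$$
As $\Delta$ is bounded, all $a_i$ are positive. Hence $\Delta=n\Sigma$, and $V(K)=n^n\det\Lambda/n!$.

Let $\kappa_n=V(B)$. Minkowski's first theorem for $\Lambda^*$ gives $\kappa_n\lambda^n\leq2^n/\det\Lambda$. Combining it with the isoperimetric inequality,
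$$\frac{S(K)}{V(K)}\geq n\Big(\frac{\kappa_n}{V(K)}\Big)^{1/n}=\Big(\frac{n!\,\kappa_n}{\det\Lambda}\Big)^{1/n}\geq\frac\lambda2\,(n!\,\kappa_n^2)^{1/n}.$$
The number $c_n=n!\,\kappa_n^2/4^n$ satisfies $c_0=c_1=1$ and $c_n/c_{n-2}=\pi^2(n-1)/(4n)>1$ for $n\geq2$. So the right hand side is larger than $2\lambda$, a contradiction.
\end{proof}

Finally, Theorem \ref{T: main 3} may suggest that Theorem \ref{T: main 2} holds with $w(C)$ in the place of $\eps(C)$ for every convex body $C$. This already fails in the plane. Hurkens \cite{Hur90} constructed a lattice-free triangle $H\subset\R^2$ with $w(H)=1+2/\sqrt3>2$. For $K=C=H$ and small $t>0$, we have
$$\frac{V(H+tH)}{V(H)}=(1+t)^2<1+t\,w(H)\leq1+t\,\mu(H)\,w(H).$$
We do not know whether such a counter-example exists with $C$ centrally symmetric.

\begin{thebibliography}{BHW72}

\bibitem[AI20]{AI20}
F.~Ambro and A.~Ito, \emph{Successive minima of line bundles}, Adv. Math. \textbf{365} (2020), 107045.

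\bibitem[Ban93]{Ban93}
W.~Banaszczyk, \emph{New bounds in some transference theorems in the geometry of numbers}, Math. Ann. \textbf{296} (1993), 625--635.

\bibitem[BHW72]{BHW72}
J.~Bokowski, H.~Hadwiger, and J.~M. Wills, \emph{Eine Ungleichung zwischen Volumen, Oberfl\"ache und Gitterpunktanzahl konvexer K\"orper im $n$-dimensionalen euklidischen Raum}, Math. Z. \textbf{127} (1972), 363--364.

\bibitem[CSS22]{CSS22}
G.~Codenotti, F.~Santos, and M.~Schymura, \emph{The covering radius and a discrete surface area for non-hollow simplices}, Discrete Comput. Geom. \textbf{67} (2022), 65--111.

\bibitem[Fed83]{Fed83}
R.~Fedder, \emph{$F$-purity and rational singularity}, Trans. Amer. Math. Soc. \textbf{278} (1983), 461--480.

\bibitem[Flat26]{Flat26}
\emph{The flatness and subspace flatness conjectures}, preprint (2026), arXiv:2612.28987.

\bibitem[FL25]{FL25}
M.~Fulger and V.~Lozovanu, \emph{Infinitesimal successive minima, partial jets and convex geometry}, preprint (2025), arXiv:2503.11042.

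\bibitem[Had70]{Had70}
H.~Hadwiger, \emph{Volumen und Oberfl\"ache eines Eik\"orpers, der keine Gitterpunkte \"uberdeckt}, Math. Z. \textbf{116} (1970), 191--196.

\bibitem[H\"or90]{Hor90}
L.~H\"ormander, \emph{The analysis of linear partial differential operators I}, 2nd ed., Springer, 1990.

\bibitem[Hur90]{Hur90}
C.~A.~J. Hurkens, \emph{Blowing up convex sets in the plane}, Linear Algebra Appl. \textbf{134} (1990), 121--128.

\bibitem[KL88]{KL88}
R.~Kannan and L.~Lov\'asz, \emph{Covering minima and lattice-point-free convex bodies}, Ann. of Math. \textbf{128} (1988), 577--602.

\bibitem[KK12]{KK12}
K.~Kaveh and A.~G. Khovanskii, \emph{Newton-Okounkov bodies, semigroups of integral points, graded algebras and intersection theory}, Ann. of Math. \textbf{176} (2012), 925--978.

\bibitem[KL17]{KL17}
A.~K\"uronya and V.~Lozovanu, \emph{Infinitesimal Newton-Okounkov bodies and jet separation}, Duke Math. J. \textbf{166} (2017), 1349--1376.

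\bibitem[Laz04]{Laz04}
R.~Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.

\bibitem[LM09]{LM09}
R.~Lazarsfeld and M.~Musta\c{t}\u{a}, \emph{Convex bodies associated to linear series}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{42} (2009), 783--835.

\bibitem[Oko96]{Oko96}
A.~Okounkov, \emph{Brunn-Minkowski inequality for multiplicities}, Invent. Math. \textbf{125} (1996), 405--411.

\bibitem[RR23]{RR23}
V.~Reis and T.~Rothvoss, \emph{The subspace flatness conjecture and faster integer programming}, Proc. 64th IEEE Symposium on Foundations of Computer Science, 2023, 974--988.

\bibitem[Sch92]{Sch92}
U.~Schnell, \emph{Minimal determinants and lattice inequalities}, Bull. London Math. Soc. \textbf{24} (1992), 606--612.

\bibitem[SW91]{SW91}
U.~Schnell and J.~M. Wills, \emph{Two isoperimetric inequalities with lattice constraints}, Monatsh. Math. \textbf{112} (1991), 227--233.

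\bibitem[Sie35]{Sie35}
C.~L. Siegel, \emph{\"Uber Gitterpunkte in convexen K\"orpern und ein damit zusammenh\"angendes Extremalproblem}, Acta Math. \textbf{65} (1935), 307--323.

\end{thebibliography}

\end{document}
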